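\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{warning}[thm]{Warning}
\newcounter{steps}[thm]
\newcommand{\step}{\par\smallskip\noindent\refstepcounter{steps}\emph{Step \arabic{steps}.} }
\newcommand{\on}{\operatorname}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}\newcommand{\fX}{\mathfrak X}
\newcommand{\sA}{\mathcal A}\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}\newcommand{\sO}{\mathcal O}
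\newcommand{\sP}{\mathcal P}\newcommand{\sV}{\mathcal V}
\newcommand{\sX}{\mathcal X}
\newcommand{\bA}{\mathbb A}\newcommand{\bG}{\mathbb G}
\newcommand{\Gr}{\on{Gr}}\newcommand{\Fl}{\on{Fl}}
\newcommand{\Ad}{\on{Ad}}\newcommand{\Hom}{\on{Hom}}
\newcommand{\Spec}{\on{Spec}}\newcommand{\Sym}{\on{Sym}}
\newcommand{\Kos}{\on{Kos}}\newcommand{\Nm}{\on{Nm}}
\newcommand{\LocSys}{\on{LocSys}}\newcommand{\Higgs}{\on{Higgs}}
\newcommand{\QCoh}{\mathsf{QCoh}}\newcommand{\IndCoh}{\mathsf{IndCoh}}
\newcommand{\Coh}{\mathsf{Coh}}\newcommand{\Q}{\mathsf Q}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Higgs bundles on the punctured disc and loops in the universal centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Local geometric Langlands predicts that quasi-coherent sheaves on the moduli of $G$-connections on the punctured disc are bi-Whittaker $D$-modules on the loop group of $\check G$. We prove the semi-classical limit of this prediction for every reductive group, with no restriction on the pole or on the spectral curve. Namely, renormalized quasi-coherent sheaves on $\fg((t))/G((t))$ are equivalent to ind-coherent sheaves on the loop space of the universal centralizer of $\check G$. For a torus this is Contou-Carr\`ere duality.

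The main tool is a $t$-structure that exists for connections as well as for Higgs fields. For connections, restriction to opers is $t$-exact, and the $t$-structure extends the perverse coherent one on the nilpotent cone. This answers a question of Raskin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The loop group of a torus is Cartier dual to the loop group of the dual torus. This theorem of Contou-Carr\`ere \cite{CC} underlies local geometric class field theory. We prove a version of it for an arbitrary reductive group.

\subsection{Some notation}
Let $k$ be algebraically closed of characteristic $0$, and put $O=k[[t]]$ and $K=k((t))$. The arc and loop spaces of an affine variety $Y$ are $Y(O)$ and $Y(K)$.

Let $G$ be connected reductive of rank $r$, with Borel subgroup $B=TN$ and Weyl group $W$. We put
\[ d=\dim B. \]
Let $\fc=\fg/\!/G=\ft/\!/W$, and let $\Delta\in\sO(\fc)$ be the product of all the roots. Fix a principal triple $(e,2\check\rho,f)$, and let $S=f+\fg^e\simeq\fc$ be the Kostant slice. Let $J\to\fc$ be the group scheme of centralizers of points of $S$. The same construction for the Langlands dual group $\check G$, acting on $\check\fg^*$, gives a group scheme $\check J$ over the same base. Its total space is the \emph{universal centralizer} of $\check G$.

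Categories of sheaves are DG categories, and functors between them are derived.

\subsection{The prediction and its limit}
Raskin \cite{Ras1} approximates Whittaker categories by invariants for compact open subgroups. It follows that bi-Whittaker $D$-modules on $\check G(K)$ form a compactly generated category with a $t$-structure. As explained in the introduction to that paper, this category should be
\[ \QCoh(\LocSys_G),\qquad \LocSys_G=\fg((t))dt/G(K). \]

Both sides are quantizations. Connections degenerate to Higgs fields, whose moduli space is the adjoint quotient $\Higgs_G=\fg((t))/G(K)$. The two-sided Whittaker reduction of $T^*\check G$ is $\check J$, so bi-Whittaker $D$-modules degenerate to sheaves on $\check J(K)$.

\subsection{The main theorem}
The category $\QCoh^{ren}(\Higgs_G)$ is defined in \S\ref{ss:cat}. It is compactly generated by objects $P_{n,V}$. Up to shift, these are direct images from the stack of Higgs bundles on the disc with a pole of order at most $n$, of the vector bundles attached to representations $V$ of $G(O)$. Taking sections along $S(K)\to\Higgs_G$ gives a functor $F$ to complexes of vector spaces (\S\ref{ss:F}). The category $\IndCoh(\check J(K))$ is recalled in \S\ref{ss:coh}.

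\begin{thmA}
For every connected reductive group $G$ there is an equivalence
\[ \Phi:\QCoh^{ren}(\Higgs_G)\xrightarrow{\ \simeq\ }\IndCoh(\check J(K)). \]
It identifies $F$ with global sections. Each $\Phi(P_{n,V})$ is a coherent sheaf, and $\Phi(P_{0,k})=\sO_{\check J(O)}$.
\end{thmA}

\subsection{The $t$-structure}
Raskin observes that the predicted equivalence would give $\QCoh(\LocSys_G)$ a $t$-structure generalizing the perverse coherent one on the nilpotent cone $\sN_G$. He asks for a construction that does not use Langlands duality. The first half of our argument gives one. For connections, $S(K)$ is the space of opers.

\begin{thmB}
There is a $t$-structure on $\QCoh(\LocSys_G)$ in which $X$ lies in degrees $\geq0$ if and only if, for every even $n\geq2$, its restriction to $t^{-n}\fg[[t]]dt$ lies in degrees $\geq n\dim B$. It has the following properties.
\begin{enumerate}
\item The functor $F$ of sections along opers is $t$-exact, and is conservative on bounded below objects.
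\item The compact generators $P_{n,V}$ lie in the heart.
\item The bounded below subcategory is the bounded below derived category of the heart.
\item Up to a shift, direct image from the locus of logarithmic connections with nilpotent residue defines a functor on $\Coh(\sN_G/G)$ that is $t$-exact for the middle perverse coherent $t$-structure.
\end{enumerate}
\end{thmB}

\begin{warning}
We do not prove the predicted equivalence for $\LocSys_G$ itself. Theorem A is its semi-classical limit, and Theorem B is one of its expected consequences.
\end{warning}

\subsection{Why is this not just Cartier duality?}
Over a good open part of the Hitchin base, Higgs bundles form a commutative group stack, and Langlands duality is duality of such stacks. See Donagi--Pantev \cite{DP} and Chen--Zhu \cite{CZ} for complete curves.

The closest earlier work is that of Dhillon, Fedorov and Pantev \cite{DFP}. They construct a perfect pairing between $J(K)$ and $\check J(K)$ over the open subset of $\fc(O)$ where the cameral cover is formally smooth. Over that subset, they deduce conjectural dualities for Higgs bundles on the disc and their modifications.

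Theorem A concerns the punctured disc and all of $\fc(K)$. There is no perfect pairing over this base. For $G=SL_2$, the fibers of $J(K)$ and $\check J(K)$ over $0$ are the additive group $K$ up to a finite group, whereas the Cartier dual of $K$ is its formal completion. Moreover, non-regular Higgs fields have non-commutative automorphism groups, and $S(K)$ misses them.

\subsection{The method}
The $t$-structure lets us work in an abelian category whose generators are torsion-free over pieces of the Hitchin base. Identities between operators on them can be checked at the generic point, where everything reduces to a torus.

The operators are supplied by the theorem of Bezrukavnikov, Finkelberg and Mirkovi\'c \cite{BFM} that $\sO(\check J)$ is the equivariant homology of the affine Grassmannian. We let a homology class act by Hecke modification at a point $t=z$ and expand in $z$. This adapts the fusion construction of Beilinson and Drinfeld \cite{BD}. The same family of modifications shows that the operators generate each $F(P_{n,V})$ from $V$. Finally, the calculation that gives the $t$-structure, applied to $\check G$, shows that we obtain all sheaves on $\check J(K)$.

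\subsection{Structure of the paper}
In \S\S\ref{s:setup}--\ref{s:t} we treat connections and Higgs fields together and prove Theorem B. The remaining sections concern Higgs fields. We study regular centralizers in \S\ref{s:J}, construct $\Phi$ in \S\ref{s:fields}, and prove Theorem A in \S\ref{s:proof}.

\section{Sheaves on the two moduli spaces}\label{s:setup}

\subsection{}
Fix $\hbar\in\{0,1\}$. Let $G(K)$ act on $\fg((t))$ by $g\cdot A=\Ad_gA-\hbar g'g^{-1}$, and let $\sL$ be the quotient. Thus $\sL$ is $\Higgs_G$ or $\LocSys_G$. Put
\[ \sX_n=t^{-n}\fg[[t]]/G(O),\qquad p_n:\sX_n\to\sL. \]
An integer $n$ is \emph{admissible} if it is even and $n\geq2\hbar$. We write the affine Grassmannian, with its possibly non-reduced structure, as a union of projective $G(O)$-stable subschemes $\Gr_i$. The letter $V$ denotes a finite-dimensional representation of $G(O)$, or an associated vector bundle.

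\subsection{The category}\label{ss:cat}
For a stack $(t^{-n}\fg[[t]]\times Y)/G(O)$ with $Y$ a product of $\Gr_i$'s, let $\Q$ denote the ind-completion of its category of perfect complexes. This is the renormalization of \cite[Appendix A]{Ras1}: it is the colimit of the categories $\QCoh$ of the finite type quotients of the stack.

The bundles $V$ generate $\Q(\sX_n)$, and they generate the connective part of its $t$-structure. The heart consists of equivariant quasi-coherent sheaves. The complex underlying $\sF\in\Q(\sX_n)$ is
\begin{equation}\label{eq:oblv}
\colim_U\ \on{RHom}(U^*,\sF),
\end{equation}
where $U$ runs over the finite-dimensional subrepresentations of $\sO(G(O))$ containing $1$. This functor is $t$-exact, and is conservative on bounded below objects.

The \v Cech nerve of $\fg((t))/G(O)\to\sL$ has terms $(\fg((t))\times\Gr^j)/G(O)$. Define $\Q$ on them as a limit under pullback over substacks of the above form, and put
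\[ \sC=\QCoh^{ren}(\sL)=\on{Tot}\,\Q\big((\fg((t))\times\Gr^\bullet)/G(O)\big). \]
An object $X$ of $\sC$ has an underlying object of $\QCoh(\sL)$. We write $X|_Y$ for its pullback to a scheme $Y$, identified with its global sections when $Y$ is affine.

For $\hbar=1$ the renormalization changes nothing. Indeed, by \cite{Ras2}, global sections on $\sX_n$ have finite cohomological dimension for $n\geq1$. So perfect complexes on the stacks above are compact and generate $\QCoh$, and $\sC=\QCoh(\LocSys_G)$.

\subsection{Generators}\label{ss:gen}
We consider pairs $(\sP,L)$ of one of two kinds:
\begin{itemize}
\item $\sP=G(O)$ and $L=t^{-n}\fg[[t]]$;
\item $\sP$ is the Iwahori subgroup and $L=t^{-1}\fn+\fg[[t]]$.
\end{itemize}
The second kind is needed only for Theorem B(4). Let $\Fl=G(K)/\sP$, and let $\sE$ be the ind-vector bundle on $\Fl$ with fiber $\fg((t))/L$. On $\fg((t))\times\Fl$ it has the section $s(A,g)=g^{-1}\cdot A$. Let
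\[ \Kos=\big[\sO\xrightarrow{s}\sE\xrightarrow{s}\textstyle\bigwedge^2\sE\to\cdots\big], \]
with $\sO$ in degree $0$.

Pullback along $p_L:L/\sP\to\sL$ has a left adjoint $p_{L!}$. For a finite-dimensional representation $E$ of $\sP$ and an affine subspace $Y\subset t^{-m}\fg[[t]]$, we have
\begin{equation}\label{eq:bc}
(p_{L!}E)|_Y=\Gamma\big(Y\times\Fl,\ (\sO_Y\boxtimes\omega_{\Fl})\otimes E\otimes\Kos\big).
\end{equation}
For $Y=t^{-m}\fg[[t]]$ this holds in $\Q(\sX_m)$. Here $\omega_{\Fl}$ is the colimit of the dualizing complexes of the projective subschemes of $\Fl$.

This is formal. For a projective map $q$ of finite Tor-dimension, $q^*$ has the left adjoint $q_!=q_*(-\otimes\omega_q)$, compatibly with base change. The inclusions of $L$ into larger lattices give $\Kos$, and the projections along projective subschemes of $\Fl$ give $\omega_{\Fl}$. One passes to the colimit, and then to the totalization by the Beck--Chevalley theorem \cite[\S4.7.5]{Lur}.

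The functors $p_n^*$ are continuous and jointly conservative. So $\sC$ is compactly generated by
\[ P_{n,V}=p_{n!}V[-nd],\qquad n\text{ admissible}. \]

\subsection{The fiber functor}\label{ss:F}
Choose a basis $e_i$ of $\fg^e$ with $[\check\rho,e_i]=(d_i-1)e_i$. Then $\sum d_i=d$. The ind-scheme $S(K)$ is the union of the affine spaces
\[ S_m=f+\bigoplus_i t^{-md_i}O\,e_i. \]
We have $S_0=S(O)$ and $S_m\simeq S_0\times\bA^{md}$. By Kostant and Drinfeld--Sokolov \cite{DS}, for either $\hbar$ the action map
\begin{equation}\label{eq:DS}
N(K)\times S(K)\to f+\fb((t))
\end{equation}
is an isomorphism.

\begin{lem}\label{l:flat}
For admissible $m$, the map $\iota_m:S_m\to\sX_m$, $A\mapsto t^{m\check\rho}\cdot A$, is flat. Its image is the open substack where the coefficient of $t^{-m}$ is regular.
\end{lem}

\begin{proof}
Multiply by $t^m$. The slice becomes $S(O)-\hbar mt^{m-1}\check\rho$, and the action becomes $\Ad_gA-\hbar t^mg'g^{-1}$. Modulo $t$, the action map is $G\times S\to\fg$, which is smooth with image $\fg^{reg}$. If $\hbar=1$ then $m\geq2$, so the coefficient of $t^j$ in the derivative term involves only earlier coefficients of $g$. Hence each later stage is an affine map whose linear part is the differential of $G\times S\to\fg$. So the maps on jets are smooth with the stated image.
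\end{proof}

Put
\[ F_m(X)=X|_{S_m}\otimes\omega_{S_m/S_0}\simeq X|_{S_m}[md],\qquad F(X)=\colim_m F_m(X). \]
For $m\leq m'$ the complex $F_m(X)$ is the $!$-restriction of $F_{m'}(X)$ to $S_m$, which defines the transition maps. In particular:
\begin{equation}\label{eq:inj}
\parbox{0.85\textwidth}{if every $F_m(X)$ is in degrees $\geq j$, then $H^jF_m(X)$ is the subspace of $H^jF(X)$ killed by the ideal of $S_m$.}
\end{equation}

\section{Two calculations on the affine Grassmannian}

\subsection{}\label{ss:loc}
We calculate \eqref{eq:bc} using first the $G(O)$-orbits and then the $N(K)$-orbits.

Suppose that $Y$ is a smooth locally closed subscheme of an ind-scheme $\fX$, whose formal neighborhood is locally the product of $Y$ with a formal affine space of countable dimension. Then the local cohomology of $\omega_\fX$ along $Y$ is the direct image of a sheaf in degree $-\dim Y$. Its filtration by order has graded pieces $\omega_Y\otimes\Sym^j\sN$, where $\sN$ is the normal bundle. This follows by passing to the colimit from the same statement for smooth varieties.

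We also use this for schemes of finite presentation over $S_0$. Dimensions and dualizing complexes are then taken relative to $S_0$. Such schemes are pulled back from finite-dimensional quotients of $S_0$, so the usual facts about duality and depth apply.

\subsection{The $G(O)$-orbits}

\begin{prop}\label{p:sph}
Let $m$ and $n$ be admissible.
\begin{enumerate}
\item The object $p_m^*P_{n,V}$ lies in degrees $\geq md$.
\item Let $\hbar=0$, and let $\Gamma_l$ be local cohomology along the zero locus of the first $l$ coefficients of $\Delta(A)$ on $t^{-m}\fg[[t]]$. Then $\Gamma_l\,p_m^*P_{n,V}$ lies in degrees $\geq c(l)$, where $c(l)\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Filter $\omega_{\Gr}$ by the orbits $\Gr^\mu$, for $\mu$ dominant, and then by order. The graded pieces are ind-vector bundles on $\Gr^\mu$ in degree $-\sum_{\alpha>0}\langle\alpha,\mu\rangle$.

Over $\Gr^\mu$, the zero locus of $s$ is a bundle of affine spaces. Its fiber at $t^\mu$ is
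\[ L_\mu=t^{-m}\fg[[t]]\cap t^{-n}\Ad_{t^\mu}\fg[[t]]. \]
The cohomology sheaves of $\Kos$ are ind-vector bundles on this locus, in degrees at least its codimension. With $\delta=m-n$, that codimension is
\[ r\max(0,\delta)+\sum_{\alpha>0}\Big(\max(0,\delta+\langle\alpha,\mu\rangle)+\max(0,\delta-\langle\alpha,\mu\rangle)\Big)\ \geq\ \delta d+\sum_{\alpha>0}\langle\alpha,\mu\rangle. \]
So every graded piece of $p_m^*p_{n!}V$ lies in degrees $\geq(m-n)d$.

(2) On each of these pieces, $\Gamma_l$ raises the lower bound by the codimension in $L_\mu$ of the zero locus of the first $l$ coefficients of $\Delta$. This locus is a cone, and $L_\mu$ contains $\ft[[t]]$. So its codimension is at least that of its intersection with $\ft[[t]]$. The latter does not depend on $\mu$. It tends to infinity with $l$, since a product of roots can vanish to high order only if one of the roots does.
\end{proof}

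\subsection{The $N(K)$-orbits}
Put $\fX=S(K)\times\Fl$. Let $Z\subset\fX$ be the zero scheme of $s$, and let $\Omega=\omega_\fX\otimes\Kos$, an ind-coherent complex. By \eqref{eq:bc},
\[ F(p_{L!}E)=\Gamma(\fX,\Omega\otimes E). \]
Put $\epsilon=nd$ for a pair of the first kind with $n$ admissible, and $\epsilon=d-r$ for a pair of the second kind. The stratification below is modeled on the decomposition of opers without monodromy in \cite{FG}.

\begin{prop}\label{p:sinf}
The nonempty intersections $Z^w$ of $Z$ with the preimages of the $N(K)$-orbits on $\Fl$ are integral affine schemes of dimension $\epsilon$. The complex $\Omega[-\epsilon]$ is a sheaf. It is built by extensions and increasing unions from direct images of projective $\sO(Z^w)$-modules. Consequently $F(p_{L!}E)$ lies in degree $-\epsilon$.

If $\hbar=0$ and $L=t^{-n}\fg[[t]]$, then this sheaf and $F(P_{n,V})$ are torsion-free $\sO(S_n)$-modules.
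\end{prop}

\begin{proof}
\step Write $w=t^\lambda v$ with $v\in W$, taking $v=1$ when $\sP=G(O)$. Let $\Fl^w=N(K)/N^w$ be the orbit through $w$. By \eqref{eq:DS},
\[ Z^w=A^w/N^w,\qquad A^w=(f+\fb((t)))\cap w\cdot L. \]
If $A^w$ is nonempty, it is an affine space under $\fb((t))\cap\Ad_wL$. In that case $f\in\Ad_wL$, which bounds $\langle\alpha,\lambda\rangle$ from below for all simple roots $\alpha$. So each nonempty stratum has only finitely many nonempty strata below it. We can therefore list the strata so that each initial union is closed.

The orbit $\Fl^w$ is an ind-affine space, and $N(K)\to\Fl^w$ has a section. Hence $A^w\simeq Z^w\times N^w$. Thus $Z^w$ is a retract of $A^w$, so it is affine, integral and formally smooth. It is of finite presentation over $S_0$, because on each $S_m$ times a projective subscheme of $\Fl$ the equation $s=0$ is a finite set of equations.

\step We calculate $\dim Z^w$. At any point, the differential of \eqref{eq:DS} is an isomorphism $\fn((t))\oplus\fg^e((t))\to\fb((t))$. It is triangular for the principal grading, with constant diagonal blocks. So it preserves relative dimensions of lattices, measured from the standard ones. Therefore
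\[ \dim Z^w=\big[\fb((t))\cap\Ad_wL:\fb[[t]]\big]-\big[\on{Lie}N^w:\fn[[t]]\big]. \]
For the first kind of pair, the two brackets are $nd-\langle2\rho,\lambda\rangle$ and $-\langle2\rho,\lambda\rangle$. For the second, put $l=\dim(\fn\cap\Ad_v\fn)$. The brackets are then $l-\langle2\rho,\lambda\rangle$ and $l-(d-r)-\langle2\rho,\lambda\rangle$. In both cases $\dim Z^w=\epsilon$.

\step The formal neighborhood of $\Fl^w$ is its product with a formal affine space: exponentiate a complement to $\fn((t))+\Ad_w\on{Lie}\sP$. So \S\ref{ss:loc} applies to $Z^w\subset\fX$. Let $\sN$ be the normal bundle.

Filter the local cohomology of $\Omega$ along $Z^w$ by the sum of the order and the exterior degree. Since $s$ vanishes on $Z^w$, this is a filtration by subcomplexes. The associated graded is
\[ \omega_{Z^w}\otimes\Sym\sN\otimes\textstyle\bigwedge^\bullet\sE, \]
with the Koszul differential of $ds:\sN\to\sE|_{Z^w}$.

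The map $ds$ is surjective. Indeed, for any point $A$ of $S(K)$ over any ring, the map
\[ \fg^e((t))\oplus\fg((t))\to\fg((t)),\qquad(u,\xi)\mapsto u+[A,\xi]+\hbar\xi' \]
is surjective, by induction on the principal grading and the equality $\fg=\fg^e\oplus[f,\fg]$. Both $\sN$ and $\sE|_{Z^w}$ are projective modules, so $ds$ splits. The Koszul complex is therefore quasi-isomorphic to $\omega_{Z^w}\otimes\Sym(\ker ds)$. Since the strata are affine, this proves the first paragraph of the proposition.

\step Let $\hbar=0$ and $L=t^{-n}\fg[[t]]$. Taking invariant polynomials shows that $Z$ lies scheme-theoretically over $S_n$. The ideal of $Z$ kills the cohomology of a Koszul complex of $s$. Finally, a nonempty $A^w$ contains $f+t^{-n}\ft[[t]]$, so $Z^w$ dominates $S_n$. This gives torsion-freeness.
\end{proof}

\section{The $t$-structure}\label{s:t}

\subsection{A first approximation}
The \emph{naive} $t$-structure on $\sC$ is the one whose connective part is generated by the $P_{n,V}$. Thus $X$ is naively coconnective if and only if $p_n^*X$ lies in degrees $\geq nd$ for all admissible $n$. This $t$-structure is right complete and compatible with filtered colimits.

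By Proposition \ref{p:sph}(1), the $P_{n,V}$ lie in its heart. The functor $F$ is left $t$-exact by Lemma \ref{l:flat}, and right $t$-exact by Proposition \ref{p:sinf}.

\subsection{What does $F$ fail to see?}

\begin{lem}\label{l:ker}
Let $X$ be naively bounded below, with $F(X)=0$.
\begin{enumerate}
\item If $\hbar=1$, then $X=0$.
\item If $\hbar=0$, then $\on{RHom}(X,P_{n,V})=0$ for all $n$ and $V$.
\end{enumerate}
\end{lem}

\begin{proof}
\step By \eqref{eq:inj} and induction on the degree, every $F_m(X)$ vanishes. By Lemma \ref{l:flat}, $X$ vanishes on the locus in $t^{-m}\fg[[t]]$ with regular leading coefficient.

Call a geometric point $A$ of $\fg((t))$ \emph{good} if some $g\cdot A$ lies in this locus, for some admissible $m$. The same $g$ carries $A+t^M\fg[[t]]$ into the locus for large $M$. So $X$ vanishes on $A+t^M\fg[[t]]$.

For $\hbar=1$ every point is good. This is \cite[Theorem 2]{FZ}: if $m\geq2$ and $A\in t^{-m}\fg[[t]]$ has nilpotent, possibly zero, leading coefficient, then some gauge transform of $A$ in $t^{-m}\fg[[t]]$ has regular nilpotent leading coefficient. The theorem is stated over $\mathbb C$. It applies over any algebraically closed field of characteristic $0$, because $A$ is defined over a countable field and the assertion is that an ind-scheme of ind-finite type is nonempty.

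For $\hbar=0$ every point with $\Delta(A)\neq0$ is good. Indeed, the transporter from $A$ to its Kostant representative is a torsor under a torus over a field of cohomological dimension one, so it has a point.

\step Let $\sF$ be the complex underlying $p_m^*X$. Let $\delta=1$ if $\hbar=1$, and let $\delta$ be any coefficient of $\Delta$ if $\hbar=0$. We claim that $\sF[\delta^{-1}]=0$.

A nonzero complex over a Noetherian ring has a nonzero derived fiber at some prime. So if the claim fails, we can inductively choose compatible points $y_M$ of $t^{-m}\fg[[t]]/t^M\fg[[t]]$, for large $M$, such that $\delta(y_M)\neq0$ and $\sF$ is nonzero on the fiber over $y_M$. A geometric point over their limit is good. This contradicts Step 1, and proves (1).

\step Let $\hbar=0$. By the definition of $\sC$, the complex $\on{RHom}(X,P_{n,V})$ is a limit of complexes $\on{RHom}(p_m^*X,\sG)$ with $\sG=\Gamma(Y,\sO_Y)\otimes p_m^*P_{n,V}$ and $Y$ projective. By Step 2, for all $j$ and $l$,
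\[ \on{RHom}(\tau^{\leq j}p_m^*X,\sG)=\on{RHom}(\tau^{\leq j}p_m^*X,\Gamma_l\sG). \]
Letting $l\to\infty$, Proposition \ref{p:sph}(2) shows that this vanishes. Now pass to the limit in $j$.
\end{proof}

\subsection{Definition}
Let $\sA_0$ be the kernel of $F$ on the naive heart. From now on we use the $t$-structure whose connective part is generated by the $P_{n,V}$ together with \emph{all} shifts of objects of $\sA_0$. Finitely generated objects of $\sA_0$ suffice, so there is a set of generators. Let $\sA$ be the heart. For $\hbar=1$ we have $\sA_0=0$, and this is the naive $t$-structure.

\begin{prop}\label{p:t}
The $P_{n,V}$ lie in $\sA$. The functor $F$ is $t$-exact, and is conservative on bounded below objects.
\end{prop}

\begin{proof}
An object is coconnective exactly when it is naively coconnective and right orthogonal to all shifts of $\sA_0$. So the first claim follows from Lemma \ref{l:ker}, and $F$ remains left $t$-exact. It is right $t$-exact because it is so on generators.

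Suppose that $X$ is coconnective and $F(X)=0$. Its naive cohomology objects lie in $\sA_0$, and it is the colimit of its naive truncations. Hence $\on{RHom}(X,X)=0$.
\end{proof}

\subsection{The derived category of the heart}

\begin{prop}\label{p:der}
For $Y\in\sA$, every element of $F(Y)$ is in the image of $F(P_{m,V})$ under some map $P_{m,V}\to Y$. The realization functor $D^b(\sA)\to\sC^b$ is an equivalence.
\end{prop}

\begin{proof}
Let $X\in\sA$, let $c:Y\to X[i]$ with $i>0$, and let $u\in F(Y)$. We find a map $P_{m,V}\to Y$ that kills $c$ and has $u$ in its image.

Since $H^iF(X)=0$, for large $m$ the element $u$ lies in $H^0F_m(Y)$ and maps to zero in $H^iF_m(X)$. Put
\[ \sK=\ker\big(\sH^0(p_m^*Y[md])\to\sH^i(p_m^*X[md])\big). \]
By flatness, $u\in\iota_m^*\sK$. As $\sK$ is an equivariant sheaf on an affine scheme, there is a map $V\to\sK$ such that $u$ is in the image of $\iota_m^*V$.

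The composite $V\to p_m^*X[md+i]$ is zero on the cohomology of underlying complexes. By \eqref{eq:oblv}, it becomes zero after composition with one of the surjections $V\otimes U^*\to V$. The adjoint map $P_{m,V\otimes U^*}\to Y$ is as required. Taking $X=0$ gives the first claim.

Let $P$ be the sum of these objects over all $u$. By Proposition \ref{p:t}, $H^0(P)\to Y$ is an epimorphism, and the other cohomology objects of $P$ vanish. Hence $\Hom(H^0(P),X[i])=\Hom(P,X[i])$, and $c$ dies on $H^0(P)$. So every class of positive degree between objects of $\sA$ is effaceable. This is the criterion of \cite[3.1.16]{BBD}.
\end{proof}

\subsection{Proof of Theorem B}
Let $\hbar=1$. Parts (1) and (2) are Proposition \ref{p:t}. By Proposition \ref{p:der}, an injective object of the Grothendieck category $\sA$ receives no maps of positive degree from objects of $\sA$. With right completeness, this gives (3); cf.\ \cite[\S1.3.3]{Lur}.

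Let $\on{res}:\sX_1\to\fg/G$ be the residue. The functor in (4) is $\sF\mapsto p_{1!}\on{res}^*\sF[-d]$, where $\sF$ is regarded as a perfect complex on $\fg/G$. Its values are compact, hence bounded.

Let $A_\lambda$ be the direct image of the line bundle $\sO(\lambda)$ on the Springer resolution. For the second pair of \S\ref{ss:gen}, the map $L/\sP\to\sX_1$ is the base change of the Springer map to $\fg/G$. It has relative dimension $-r$. So $A_\lambda$ is sent to $p_{L!}E[r-d]$ for a character $E$. By Proposition \ref{p:sinf}, $F$ sends this to degree $0$.

By \cite{Bez}, the connective and coconnective parts of the perverse coherent $t$-structure are generated under extensions by objects $A_\lambda[i]$ with $i\geq0$ and $i\leq0$, respectively. So (4) follows from (1). \qed

\section{Regular centralizers}\label{s:J}

\subsection{}
From now on $\hbar=0$. Put $R=\sO(S_0)$, and let $\gamma\in S(R[[t]])$ be the universal point. The symbols $Z$ and $\Omega$ refer to $L=\fg[[t]]$, so $Z$ is the family of affine Springer fibers over $S_0$. Put $Z_i=Z\cap(S_0\times\Gr_i)$ and $P_V=P_{0,V}$.

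Multiplication by $t^2$ is an automorphism of $\sL$ taking $\sX_{n+2}$ to $\sX_n$. It is compatible with the automorphisms of $S(K)=\fc(K)$ and $\check J(K)$ that come from the scaling action of $\bG_m$. We call this \emph{rescaling}. It reduces statements about a single admissible $n$ to the case $n=0$.

\subsection{Contou-Carr\`ere duality}\label{ss:cc}
The symbol of \cite{CC} is a perfect skew-symmetric pairing on $\bG_m(K)$. It is trivial on $\bG_m(O)\times\bG_m(O)$. We normalize it by
\[ \langle t-b,u\rangle=u(b),\qquad\langle t-b,t-c\rangle=-1, \]
for $b,c$ nilpotent and $u\in\bG_m(O)$. It induces a pairing of $T(K)$ with $\check T(K)$. Representations of $T(K)$ are then discrete $\sO(\check T(K))$-modules, with $y$ acting as $\langle y,-\rangle$. Likewise, representations of $T(O)$ are discrete $\sO(\Gr_{\check T})$-modules. The induced representation $\Gamma(\Gr_T,\omega\otimes V)$ is the pullback of $V$ along $\check T(K)\to\Gr_{\check T}$.

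Represent points of $\Gr_T$ by Laurent polynomials $y$ whose coordinates have the form $t^j(1+b_1t^{-1}+\cdots+b_lt^{-l})$, with the $b_i$ nilpotent. The function $y(t-z)$ has two expansions. For $z$ invertible it is an arc $y_0$. For $z$ formal it is a loop $y_\infty$. For $\xi\in\check T(K)$ we have the following equality of Laurent series in $z$:
\begin{equation}\label{eq:rec}
\langle y_\infty,\xi\rangle\,\langle y_0,\xi\rangle^{-1}=\langle y,\xi(z+t)\rangle.
\end{equation}
To check this form of Weil reciprocity, take $T=\bG_m$. After a faithfully flat extension, bimultiplicativity reduces us to $y=t-b$, and to $\xi\in\bG_m(O)$ or $\xi=t-c$. In each case both sides equal $\xi(z+b)$.

\subsection{The generic fiber}\label{ss:generic}
Let $S_0^\circ\subset S_0$ be the locus where $\gamma(0)$ is regular semisimple. Over a faithfully flat cover of $S_0^\circ$, we can conjugate $\gamma$ by $G(O)$ to a point $x$ of $\ft[[t]]$. This identifies $J(K)$ with $T(K)$, $\check J(K)$ with $\check T(K)$, and $Z$ with $\Gr_T$. In particular, $Z_i$ is finite and flat over $S_0^\circ$.

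Let $k'$ be an algebraic closure of the fraction field of $R$. By Proposition \ref{p:sinf} and \eqref{eq:inj}, we have $F(P_V)=H^0F_0(P_V)$, and this module is torsion-free. Over $k'$ the zero locus of $s$ is discrete, so $H^0$ of \eqref{eq:bc} consists of the distributions killed by $s$. Thus
\begin{equation}\label{eq:gen}
F(P_V)\hookrightarrow F(P_V)\otimes_Rk'=\Gamma(\Gr_T,\omega\otimes V)_{k'}.
\end{equation}
The natural action of $J(K)_{k'}=T(K)_{k'}$ on the right is by translation. By \S\ref{ss:cc}, the right side is a discrete $\sO(\check J(K))$-module. Our goal is to show that $F(P_V)$ is the submodule generated by $V$.

\subsection{The norm}\label{ss:norm}
Let $\Pi$ be the Weil restriction of the constant group scheme $T$ along $\ft\to\fc$. We use two facts from \cite[\S\S2.3--2.4]{Ngo}. The smooth group scheme $J$ is an open subgroup of $\Pi^W$. The center $Z_G$ surjects onto the component group of each fiber of $J$.

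The norm $\Nm=\prod_{w\in W}w:\Pi\to\Pi^W$ is surjective on Lie algebras, and $\Pi$ has connected fibers. So $\Nm$ lands in $J$, and $Z_G\times\Pi\to J$ is smooth and surjective. Hence
\begin{equation}\label{eq:norm}
Z_G\times\Pi(O)\to J(O)\quad\text{is faithfully flat.}
\end{equation}
The same holds for $\check G$, with $\check\Pi$ in place of $\Pi$. The use of the norm below is borrowed from the global theory; cf.\ \cite{CZ}.

\begin{lem}\label{l:pair}
The function $\langle y,\Nm g\rangle$, defined over $S_0^\circ$, extends to a regular function on $J(K)\times_{\fc(K)}\check\Pi(O)$ that is invariant under $J(O)$. The same holds with $G$ and $\check G$ exchanged.
\end{lem}

\begin{proof}
For an $A$-point of $S_0$, put $\widetilde O=A[[t]]\otimes_{\sO(\fc)}\sO(\ft)$. This is free of rank $|W|$ over $A[[t]]$. For $y\in\widetilde O[t^{-1}]^\times$, $g\in\widetilde O^\times$ and large $M$, consider
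\[ \det\big(g\mid t^{-M}\widetilde O/y\widetilde O\big)\cdot\det\big(g\mid t^{-M}\widetilde O/\widetilde O\big)^{-1}. \]
These are determinants on finite projective $A$-modules, and they depend on $y$ only through $y\widetilde O$. Using dual bases of cocharacters, we get a function on $\Pi(K)\times_{\fc(K)}\check\Pi(O)$. When $\widetilde O=\prod_WA[[t]]$, it is a product of symbols. For $y\in J(K)$ this product is $\prod_w\langle wy,g_w\rangle=\langle y,\Nm g\rangle$.
\end{proof}

\subsection{The vacuum}
Put $\sV=F(P_k)=\Gamma(\fX,\Omega)$.

By Proposition \ref{p:sinf}, $Z_i$ has dimension $\leq0$ relative to $S_0$. So the Grothendieck dual of any coherent sheaf on $Z_i$ lies in degrees $\geq0$. Applying this to the homology sheaves of the Koszul chain complexes of $s$ gives
\begin{equation}\label{eq:omega}
\Omega=\colim_i\sH^0(\omega_{Z_i}),\qquad\sV=\colim_i\Hom_R(\Gamma(Z_i,\sO),R).
\end{equation}
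So an element $a\in\sV$ is a distribution along the fibers of $Z\to S_0$. Over $S_0^\circ$ it has a Fourier transform
\[ \hat a(\xi)=a(\langle-,\xi\rangle),\qquad\xi\in\check J(O). \]

We recall the theorem of \cite{BFM}; see also \cite{YZ}. Fixed point localization embeds $H_*^G(\Gr)=H_*^T(\Gr)^W$ into $\sO(\ft^{rs}\times\check T)^W$, and \emph{the image is $\sO(\check J)$}. The theorem is stated there for almost simple groups. The general case follows by taking products and central isogenies.

\begin{prop}\label{p:vac}
For every $a\in\sV$, the function $\hat a$ is regular on $\check J(O)$. Every function on $\check J$, pulled back to $\check J(O)$, has the form $\hat a$.
\end{prop}

\begin{proof}
\step Let $U\subset S_0$ be the locus where $\Delta(\gamma)$ vanishes to order at most $1$. Its complement has codimension at least $2$, since $\Delta$ is squarefree on $\fc$.

As a function on $\fg$, $\Delta$ vanishes to second order along the non-regular locus. This can be checked at subregular semisimple elements, where it reduces to $\mathfrak{sl}_2$. So over $U$, every point of $Z$ is a lattice on which the Higgs field is regular modulo $t$. By Lemma \ref{l:flat}, $J(K)\to Z$ is a $J(O)$-torsor over $U$.

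The function of Lemma \ref{l:pair} therefore descends to $Z\times_{S_0}\check\Pi(O)$ over $U$. Applying $a$, we see that $\hat a\circ\Nm$ is regular over $U$. Since $\check\Pi(O)$ is pro-smooth over $S_0$, it is regular everywhere.

We may assume that $a$ is supported on one connected component of $\Gr$. Then $\hat a$ transforms under $Z_{\check G}$ by a character. By \eqref{eq:norm}, $\hat a$ is regular.

\step Take a Bott--Samelson resolution of an Iwahori orbit closure in $\Gr$, and induce it to $G(O)$. We get a smooth projective $G(O)$-variety $Y$ with maps $\pi:Y\to\Gr$ and $Y\to G/B$. It has finitely many $T$-fixed points, and the tangent weights there are roots.

The element $\gamma$ defines a vertical vector field on $S_0\times Y$. Let $\sK$ be its Koszul chain complex. The leftmost term of $\sK$ is $\omega_Y$, so the trace gives a functional $\Gamma(S_0\times Y,\sK)\to R$.

On $S_0\times G/B$, the corresponding Koszul complex resolves $\sO(S_0\times_\fc\ft)$. So any $\varphi\in\sO(\ft)$ gives a class in $H^0(\sK)$, by which we multiply the functional. On $\Gr$, the bundle $\sE$ is the tangent bundle and $s$ is the vector field of $\gamma$. So the functional pushes forward along $\pi$ to an element $a$ of $H^0F_0(P_k)=\sV$.

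Over $k'$, the zeros of the vector field are the $T$-fixed points $p$, and they are simple. The determinant of its linearization at $p$ is $e_p(x(0))$, where $e_p$ is the product of the tangent weights. As in Bott's residue formula \cite{Bott}, we get, up to a common sign,
\[ \hat a=\sum_p\frac{\varphi(p)}{e_p(x(0))}\,e^{\pi(p)}. \]
Here $\pi(p)$ is a cocharacter of $T$, and $e^{\pi(p)}$ is the corresponding character of $\check T$.

This is the localization of $\pi_*(\varphi\cap[Y])\in H_*^G(\Gr)$. Such classes span $H_*^G(\Gr)$. Indeed, they include the $W$-averages of all $\sO(\ft)$-multiples of Bott--Samelson classes.
\end{proof}

\subsection{Density of the generic fiber}

\begin{prop}\label{p:dense}
Every affine closed subscheme $Y$ of $\check J(K)$ lying over $S_0$ is contained in one whose coordinate ring is torsion-free over $R$.
\end{prop}

\begin{proof}
We use $\check Z$, $\check Z_i$, $\check\Omega$ and $\check\fX$, the analogues for $\check G$ of the objects above. The map $\check J(K)|_{S_0}\to\check Z$ is a base change of $\iota_0$, so it is flat and affine. The image of $Y$ lies in some $\check Z_i$. It suffices to find a torsion-free closed subscheme of $\check Z$ containing $\check Z_i$.

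The trace map $\omega_{\check Z_i}\to\omega_{\check\fX}$ factors through $\check\Omega$. By Proposition \ref{p:sinf}, $\check\Omega$ is a torsion-free sheaf killed by the ideal of $\check Z$. Since $\omega_{\check Z_i}$ is compact, the map factors through a finitely generated subsheaf $\sH\subset\check\Omega$. The scheme-theoretic support of $\sH$ is a torsion-free closed subscheme of $\check Z$.

A local function that kills $\sH$ also kills the trace map. Under Grothendieck duality, the trace map is the section $1$ of $\mathcal{H}om(\omega_{\check Z_i},\omega_{\check\fX})=\sO_{\check Z_i}$. So the support of $\sH$ contains $\check Z_i$.
\end{proof}

\section{Hecke modifications at a nearby point}\label{s:fields}

\subsection{}
A function $\varphi$ on $\check J(O)$ defines functions $\varphi_{[j]}$ on $\check J(K)$ by
\[ \varphi(\xi(z+t))=\sum_j\varphi_{[j]}(\xi)\,z^j. \]
Those with $\varphi\in\sO(\check J)$ generate $\sO(\check J(K))$ topologically. For $a\in\sV$, we now construct operators that realize the functions $\hat a_{[j]}$.

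\subsection{Construction}\label{ss:constr}
Let $\tau:R\to R[[z]]$ classify $\gamma(z+t)$. It is the usual inclusion followed by an automorphism of $R[[z]]$. Since $R$ is coherent, $\tau$ is flat.

Represent $a$ on some $Z_i$, and put $Y=Z_i\times_{R,\tau}\Spec R[[z]]$. A point of $Y$ is a modification of the trivial $G$-bundle at $t=z$ on which $\gamma$ has no pole. Restricting the modified Higgs bundle to the formal disc at $t=0$ gives a map $h:Y\to\sX_0$.

Let $h_0:Y\to S_0\to\sX_0$ be the unmodified Higgs bundle, defined by the usual inclusion $R\subset R[[z]]$. The two maps are related in two ways.
\begin{enumerate}
\item[(a)] Where $z$ is invertible, the modification is away from $0$. So $h\simeq h_0$ as maps to $\sX_0$.
\item[(b)] Modulo $z^l$, the modification is supported at $0$. So $h\simeq h_0$ as maps to $\sL$.
\end{enumerate}

Let $X\in\sC$, and let $E\to p_0^*X$ be a map from a perfect complex. Let $\omega_Y$ be the dualizing complex of $Y$ relative to $R[[z]]$. By (b) and the trace, we have compatible \emph{expansion maps}
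\begin{equation}\label{eq:exp}
\Gamma(Y,\omega_Y\otimes h^*E)\to F_0(X)\otimes k[z]/z^l.
\end{equation}
By (a) and multiplication by $\tau^*a$, we have an $R$-linear map
\[ \iota_0^*E\to\Gamma(Y,\omega_Y\otimes h^*E)[z^{-1}]. \]
Its source is perfect over $R$. So after multiplication by some $z^M$ it lifts to $\Gamma(Y,\omega_Y\otimes h^*E)$, uniquely up to increasing $M$. Apply \eqref{eq:exp} and divide by $z^M$. We obtain a Laurent series
\[ a(z)=\sum_ja_{[j]}z^j,\qquad a_{[j]}:\iota_0^*E\to F_0(X), \]
of morphisms in the derived category of $R$.

Now $p_0^*X$ is a filtered colimit of such $E$. So for every complex $C$ of $R$-modules we get operators $a_{[j]}$ on $H^*(F_0(X)\otimes_RC)$. They are natural in $X$ and in $C$.

\subsection{Split fibers}
Let $k'$ now be any algebraically closed extension of $k$. Call $\gamma\in S(k'[[t]])$ \emph{split} if $\gamma=\Ad_gx$ with $g\in G(k'((t)))$ and $x\in\ft(k'((t)))$ regular. We do not assume that $x(0)$ is regular. The cohomology of $X|_\gamma$ is a representation of $T(K)_{k'}$, so it is an $\sO(\check J(K))$-module.

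\begin{lem}\label{l:split}
If $\gamma$ is split, then $a_{[j]}$ acts on $H^*(X|_\gamma)$ as the function $\hat a_{[j]}$.
\end{lem}

\begin{proof}
Base change $Y$ along $R[[z]]\to k'[[z]]$. The point $\gamma(z+t)$ lies in $S_0^\circ(k'((z)))$. So the generic fiber of $Y$ is a finite subscheme of $\Gr_T$, with no derived structure. Let $y$ be its universal point, represented as in \S\ref{ss:cc}.

Choose a finite flat $k'[[z]]$-algebra $A$ and a map $\Spec A\to Y$ inducing an isomorphism on generic fibers. Enlarging $A$, we may assume that it contains the nilpotent coefficients of $y$. After multiplication by a power of $z$, the functional $a$ factors through restriction to $\Spec A$. So we may calculate $a(z)$ on $\Spec A$.

There, $g\,y(t-z)$ is a frame of the modified bundle over $A[[t]][t^{-1}]$, and the Higgs field in this frame is $x$. So the map $\Spec A\to\sL$ is isomorphic to the constant map. The isomorphism (a) differs from this one by $y_0$, and the isomorphism (b) differs from it by $y_\infty$. Therefore
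\[ a(z)u=a\big(y_\infty y_0^{-1}\cdot u\big). \]
By \eqref{eq:rec}, this is multiplication by the function $\xi\mapsto a(\langle y,\xi(z+t)\rangle)=\hat a(\xi(z+t))$.
\end{proof}

\subsection{Generation}
The unit of adjunction gives a map $V\to F(P_V)$.

\begin{lem}\label{l:cyc}
The $R$-module $F(P_V)$ is spanned by the elements $a_{[j]}v$, for $a\in\sV$, $j\in\mathbb Z$ and $v\in V$.
\end{lem}

\begin{proof}
Consider the sheaf $\sG=\tau^*\Omega\otimes h^*V$ on the union of the schemes $Y$. By Proposition \ref{p:sinf} and flatness of $\tau$, it is built from direct images of sheaves on affine schemes. So it has no higher cohomology. Multiplication by $z$ is injective on $\sG$, with cokernel $\Omega\otimes V$. Hence any $u\in F(P_V)$ lifts to a section $\widetilde u$ of $\sG$.

By \eqref{eq:omega}, $\widetilde u$ comes from $H^0(Y,\omega_Y\otimes h^*V)$ for some $Y$. Apply \eqref{eq:exp} with $X=P_V$ and $E=V$. Modulo $z$ this is the base change map that defines \eqref{eq:bc}. So the expansion of $\widetilde u$ has constant term $u$.

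On the other hand, (a) gives $\Gamma(\sG)[z^{-1}]=\sV\otimes_{R,\tau}R((z))\otimes V$. So the expansion is a finite sum $\sum r_i(z)a_i(z)v_i$ with $r_i(z)\in R((z))$. Take the constant term.
\end{proof}

\subsection{The functor}
An $\sO(\check J(K))$-module is \emph{discrete} if each of its elements is killed by the ideal of some affine closed subscheme.

\begin{prop}\label{p:Phi}
The restriction of $F$ to $\sA$ lifts to a functor $\Phi$ to discrete $\sO(\check J(K))$-modules. The module $\Phi(P_V)$ is the submodule of the right side of \eqref{eq:gen} generated by $V$. The same holds for $P_{n,V}$ after rescaling.
\end{prop}

\begin{proof}
\step Apply Lemma \ref{l:split} at the geometric generic point of $S_0$. By the second assertion of Proposition \ref{p:vac}, $F(P_V)$ is stable under topological generators of $\sO(\check J(K))$. So it is a submodule of its generic fiber. By the first assertion and Lemma \ref{l:cyc}, it is generated by $V$. Rescaling gives a module structure on each $F(P_{n,V})$.

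\step We must compare these structures for different $n$. By rescaling \S\ref{ss:constr}, for each admissible $m$ we have operators on $H^*(F_m(X)\otimes_{\sO(S_m)}C)$ that act on split fibers as the generators $\varphi_{[j]}$, $\varphi\in\sO(\check J)$. Call them \emph{operators of level $m$}.

Let $n\leq m$, and let $\gamma$ be a geometric generic point of $S_n$. It is a split point of $S_m$. For $P=P_{n,V}$ we have
\[ H^0F_m(P)\xleftarrow{\ \simeq\ }H^0F_n(P)\hookrightarrow H^{nd}(P|_\gamma). \]
Both maps come from tensoring $F_m(P)$ with a map of $\sO(S_m)$-complexes. So they commute with the operators of level $m$. Hence on $F(P_{n,V})$, the operators of every level $m\geq n$ give the module structure of Step 1.

\step Let $X\in\sA$ and $u\in F(X)$. By Proposition \ref{p:der}, $u$ comes from some $F(P_{n,V})$. The operators of each level commute with all morphisms in $\sC$. So their action on $u$ is independent of the level once the level is large. For the same reason they satisfy the relations of $\sO(\check J(K))$, and the resulting module is discrete and functorial in $X$.
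\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Abelian categories}

\begin{thm}\label{t:ab}
The functor $\Phi$ is an equivalence from $\sA$ to the category of discrete $\sO(\check J(K))$-modules.
\end{thm}

\begin{proof}
By Proposition \ref{p:t}, $\Phi$ is exact and faithful, and it preserves direct sums.

\step Let $M\subset\Phi(P_V)$ be a submodule. We show that it comes from a subobject of $P_V$.

Put $\sF=\sH^0(p_0^*P_V)$, so that $\Phi(P_V)=\iota_0^*\sF$. By Lemma \ref{l:flat}, the regular locus of $\sX_0$ is the classifying stack of $J(O)$ over $S_0$. So $J(O)$ acts on $\Phi(P_V)$.

On the generic fiber, a point $g$ of $\Pi(O)$ acts through $\Nm$ as multiplication by $\langle\Nm g,-\rangle$. By Lemma \ref{l:pair}, this function is regular on $\Pi(O)\times_{\fc(K)}\check J(K)$. Since $\Phi(P_V)\otimes_R\sO(\Pi(O))$ is torsion-free, the same formula gives the action over all of $S_0$. Similarly, $Z_G$ acts by functions that factor through $\pi_0(\check G(K))=X^*(Z_G)$. So $M$ is stable under $Z_G\times\Pi(O)$. By \eqref{eq:norm}, it is stable under $J(O)$.

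Thus $M$ descends to a subsheaf of $\sF$ on the regular locus. Let $\sK\subset\sF$ be its maximal extension to $\sX_0$. Every map $V'\to\sK$ gives a map $P_{V'}\to P_V$. Its image under $\Phi$ lies in $M$, because $V'$ generates $\Phi(P_{V'})$. These images span $M=\iota_0^*\sK$, which proves the claim.

\step It follows that every submodule of any $\Phi(X)$ comes from a subobject of $X$. Indeed, it suffices to treat cyclic submodules. By Proposition \ref{p:der}, these are images of cyclic submodules of modules $\Phi(P_{n,V})$.

Applying this to the graph of a homomorphism $\Phi(X)\to\Phi(X')$ shows that $\Phi$ is full. Its essential image is closed under sums, submodules and quotients.

\step It remains to show that $\sO(Y)$ is in the essential image for every affine closed subscheme $Y\subset\check J(K)$. By rescaling and Proposition \ref{p:dense}, we may assume that $Y$ lies over $S_0$ and is torsion-free.

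The geometric generic fiber of $Y$ lies over a finite subscheme $Y_0\subset\Gr_{\check T}$. Then $\sO(Y_0)$ is a finite-dimensional representation of $T(O)$. Since $T(O)$ is closed in $G(O)$, it is a subquotient of the restriction of some representation $V$ of $G(O)$.

By \eqref{eq:gen} and \S\ref{ss:cc}, a function that kills $\Phi(P_V)$ vanishes on the generic fiber of $Y$. So it vanishes on $Y$. Thus $\sO(Y)$ is a quotient of $\sO(\check J(K))/\on{Ann}\Phi(P_V)$. The latter embeds in $\Phi(P_V)^{\oplus\dim V}$.
\end{proof}

\subsection{Coherent sheaves on $\check J(K)$}\label{ss:coh}
Let $Y_i\subset\check J(K)|_{S_0}$ be the preimage of $\check Z_i$. Call the $Y_i$ and their rescalings \emph{standard}. Standard subschemes exhaust $\check J(K)$, and inclusions between them are finitely presented.

Write $\bA^\infty$ for the spectrum of a polynomial ring in countably many variables. Each standard subscheme has the form $Y'\times\bA^\infty$, with $Y'$ affine of finite type. Indeed, $Y_i$ is a $\check J(O)$-torsor over a quasi-compact open subset of $\check Z_i$. Since $Y_i$ is affine, so is its quotient by a deep enough congruence subgroup. That quotient is finitely presented over $R$. The remaining steps in the tower are torsors under trivial vector bundles on affine schemes, so they are trivial.

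A discrete module is \emph{coherent} if it is finitely presented on a standard subscheme. Let $\Coh(\check J(K))$ be the subcategory of the bounded derived category of discrete modules consisting of complexes with coherent cohomology. Its ind-completion is $\IndCoh(\check J(K))$.

\begin{prop}\label{p:coh}
The modules $\Phi(P_{n,V})$ are coherent. They generate $\Coh(\check J(K))$ under shifts, cones and direct summands.
\end{prop}

\begin{proof}
\step The module $\Phi(P_V)$ is a quotient of $\sO(Y_i)\otimes V$ for some $i$. Its generic fiber is finitely presented, by \S\ref{ss:cc}. So it is the quotient of a finitely presented module $M$ by its $R$-torsion.

We can choose the decomposition $Y_i=Y'\times\bA^\infty$ so that $M$ is pulled back from $Y'$. We can also arrange that $Y'$ lies over a finitely generated polynomial subring $R'\subset R$, and that the other variables of $R$ are among the coordinates of $\bA^\infty$. The $R$-torsion of $M$ is then pulled back from the $R'$-torsion on $Y'$. So $\Phi(P_V)$ is finitely presented.

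\step Let $M$ be any coherent module. By Step 3 of Theorem \ref{t:ab}, its support is contained in that of some $P=\Phi(P_{n,V})$. Choose a standard subscheme $Y'\times\bA^\infty$ on which $M$ and $P$ are pulled back from coherent sheaves $M'$ and $P'$ on $Y'$.

Embed $Y'$ in $\bA^l$. The ind-scheme $\check J(K)$ is formally smooth, since $\check J$ is smooth and affine. So the inclusion of $Y'\times\bA^\infty$ extends compatibly to all of its infinitesimal neighborhoods in $\bA^l\times\bA^\infty$. Pulling back from $\bA^l$ and pushing forward gives an exact functor from coherent sheaves on $\bA^l$ supported on $Y'$ to discrete modules. It sends $M'$ to $M$ and $P'$ to $P$.

The bounded derived category of the source is the category of perfect complexes on $\bA^l$ supported on $Y'$. By the Hopkins--Neeman theorem \cite{Nee}, a perfect complex over a Noetherian ring lies in the thick subcategory generated by any perfect complex whose support contains its own. So $M'$ is generated by $P'$, and $M$ is generated by $P$.
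\end{proof}

\subsection{Proof of Theorem A}
By Proposition \ref{p:der} and Theorem \ref{t:ab}, $\sC^b$ is the bounded derived category of discrete $\sO(\check J(K))$-modules. Under this equivalence the $t$-exact functor $F$ becomes the forgetful functor.

The compact objects of $\sC$ form the thick subcategory generated by the $P_{n,V}$. By Proposition \ref{p:coh}, this is $\Coh(\check J(K))$. Taking ind-completions gives the equivalence and its compatibility with $F$.

Finally, by Proposition \ref{p:Phi}, $\Phi(P_{0,k})$ is the image of $\sO(\check J(K))$ in $\sO(\check J(O))\otimes_Rk'$. Since $\check J(O)$ is flat over $R$, this image is $\sO(\check J(O))$. \qed

\begin{thebibliography}{Ras2}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque} 100, 1982.

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld. \emph{Chiral algebras}. AMS Colloquium Publications 51, 2004.

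\bibitem[Bez]{Bez} R.~Bezrukavnikov. Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone. \emph{Represent. Theory} 7, 2003.

\bibitem[BFM]{BFM} R.~Bezrukavnikov, M.~Finkelberg and I.~Mirkovi\'c. Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices. \emph{Compos. Math.} 141, 2005.

\bibitem[Bott]{Bott} R.~Bott. Vector fields and characteristic numbers. \emph{Michigan Math. J.} 14, 1967.

\bibitem[CC]{CC} C.~Contou-Carr\`ere. Jacobienne locale, groupe de bivecteurs de Witt universel, et symbole mod\'er\'e. \emph{C. R. Acad. Sci. Paris} 318, 1994.

\bibitem[CZ]{CZ} T.-H.~Chen and X.~Zhu. Geometric Langlands in prime characteristic. \emph{Compos. Math.} 153, 2017.

\bibitem[DFP]{DFP} G.~Dhillon, R.~Fedorov and T.~Pantev. On the local Langlands duality for Hitchin systems. arXiv:2612.34445, 2026.

\bibitem[DP]{DP} R.~Donagi and T.~Pantev. Langlands duality for Hitchin systems. \emph{Invent. Math.} 189, 2012.

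\bibitem[DS]{DS} V.~Drinfeld and V.~Sokolov. Lie algebras and equations of Korteweg--de Vries type. \emph{J. Soviet Math.} 30, 1985.

\bibitem[FG]{FG} E.~Frenkel and D.~Gaitsgory. Local geometric Langlands correspondence and affine Kac--Moody algebras. In \emph{Algebraic geometry and number theory}, Birkh\"auser, 2006.

\bibitem[FZ]{FZ} E.~Frenkel and X.~Zhu. Any flat bundle on a punctured disc has an oper structure. \emph{Math. Res. Lett.} 17, 2010.

\bibitem[Lur]{Lur} J.~Lurie. \emph{Higher algebra}. 2017.

\bibitem[Nee]{Nee} A.~Neeman. The chromatic tower for $D(R)$. \emph{Topology} 31, 1992.

\bibitem[Ng\^o]{Ngo} B.~C.~Ng\^o. Le lemme fondamental pour les alg\`ebres de Lie. \emph{Publ. Math. IH\'ES} 111, 2010.

\bibitem[Ras1]{Ras1} S.~Raskin. $\mathcal W$-algebras and Whittaker categories. arXiv preprint, 2016.

\bibitem[Ras2]{Ras2} S.~Raskin. On the notion of spectral decomposition in local geometric Langlands. arXiv:1511.01378, 2015.

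\bibitem[YZ]{YZ} Z.~Yun and X.~Zhu. Integral homology of loop groups via Langlands dual groups. \emph{Represent. Theory} 15, 2011.

\end{thebibliography}
\end{document}
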